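\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\mmp}{{\cal M}^+_{\lambda,\Lambda}}
\newcommand{\mmm}{{\cal M}^-_{\lambda,\Lambda}}
\newcommand{\Np}{\widetilde N_+}
\newcommand{\Nm}{\widetilde N_-}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cU}{{\cal U}}
\newcommand{\nn}{\nu\otimes\nu}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent{\bf Proof.} }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\bremark}{\begin{remark}\em}
\newcommand{\eremark}{\end{remark}}

\begin{document}

\centerline{\bf THE LEAST CRITICAL EXPONENT FOR FULLY NONLINEAR}
\centerline{\bf UNIFORMLY ELLIPTIC OPERATORS}
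\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

For the Laplacian in dimension $N\ge3$, the Sobolev exponent $(N+2)/(N-2)$ can be
recognized in two ways. Below it, the Dirichlet problem for $\Delta u+u^p=0$ has a
positive solution in every bounded domain, and from it on there is none in a ball.
It is also the threshold for positive solutions in the whole space. Gidas and Spruck
\cite{GS} proved that there are none for smaller $p>1$, and Caffarelli, Gidas and
Spruck \cite{CGS} classified them at the critical exponent. The classical proofs rest
on integration by parts or on the Kelvin transform.

Neither tool is available for the equation
\begin{equation}\label{eq}
F(D^2u)+u^p=0,\qquad p>1,
\end{equation}
when $F$ is a general uniformly elliptic operator. Fix $N\ge2$ and
$0<\lambda<\Lambda$, and let $\mmp(M)$ and $\mmm(M)$ be Pucci's extremal operators,
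that is, the maximum and the minimum of $\tr(AM)$ over $\lambda I\le A\le\Lambda I$.
We denote by $\cF$ the class of all functions $F$ on the symmetric $N\times N$ matrices
such that
\begin{equation}\label{class}
\mmm(X)\le F(M+X)-F(M)\le\mmp(X),\qquad F(sM)=sF(M)\quad(s\ge0).
\end{equation}
These are the Bellman and Isaacs operators with constant coefficients. They need not
be convex, concave, differentiable or rotationally invariant.

Each characterization of the Sobolev exponent gives a critical exponent for $F$. Let
$p_L(F)$ be the supremum of the numbers $q$ such that, for $1<p<q$, equation
\eqref{eq} has no positive solution in $\R^N$. Let $p_D(F)$ be the supremum of those
$q$ such that, for $1<p<q$, it has a positive solution with zero boundary values in
every bounded $C^2$ domain. We also write
$$
p(n)=\frac{n+2}{n-2}\quad(n>2),\qquad p(n)=\infty\quad(n\le2),
$$
$$
\Np=\frac\lambda\Lambda(N-1)+1,\qquad \Nm=\frac\Lambda\lambda(N-1)+1 .
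$$

Esteban, Felmer and Quaas \cite{EFQ} studied the linear operators
$$
Q^+u=\lambda\Delta u+(\Lambda-\lambda)\partial_r^2u,\qquad
Q^-u=\Lambda\Delta u-(\Lambda-\lambda)\partial_r^2u,\qquad r=|x|,
$$
whose critical exponents for radial solutions are $p(\Np)$ and $p(\Nm)$. They
conjectured that these two operators are extremal, in the sense that every operator
with ellipticity constants $\lambda,\Lambda$ has its critical exponent in the interval
\begin{equation}\label{interval}
\big[\,p(\Nm),\ p(\Np)\,\big].
\end{equation}
The conjecture agrees with the analysis of radial solutions by Felmer and Quaas, for
Pucci's operators in \cite{FQ03} and for a larger class of extremal operators in
\cite{FQ06}.

Without radial symmetry, the available Liouville theorems concern supersolutions. They
were obtained by Cutr\`\i\ and Leoni \cite{CL} for Pucci's operators, and by Armstrong
and Sirakov \cite{AS} for every $F\in\cF$. If the fundamental solution of $F$ is
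homogeneous of degree $-\alpha^*<0$, then positive supersolutions exist if and only if
$p>1+2/\alpha^*$. The range valid throughout $\cF$ is thus $p\le1+2/(\Nm-2)$, and no
argument about supersolutions can enlarge it. Whether the theorem of Gidas and Spruck
extends to fully nonlinear equations is stated as an open question in \cite{AS}.

In this article we extend that theorem to the whole class $\cF$, with the best possible
exponent. We prove that
\begin{equation}\label{main}
\min_{F\in\cF}\,p_L(F)=p(\Nm)=1+\frac4{\Nm-2},
\end{equation}
which is the lower bound conjectured in \cite{EFQ}. Solutions are understood in the
viscosity sense, and nothing is assumed about them at infinity. We also classify the
solutions at $p=p(\Nm)$. They exist only if $F$ agrees with $Q^-$ on the functions
$(\rho^2+|x-c|^2)^{-(\Nm-2)/2}$, and then they are multiples of these functions. For
every other operator $p_L(F)>p(\Nm)$. The minimum in \eqref{main} is attained by
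$$
P^-(M)=\Lambda\tr M-(\Lambda-\lambda)\mu_{\max}(M),
$$
where $\mu_{\max}$ is the largest eigenvalue. These results are Theorems \ref{T1} and
\ref{T2}, which also give a universal interior estimate. For an individual concave
operator we obtain in addition $p_L(F)\ge1+4/(\alpha^*+1)$, which goes beyond the range
of \cite{AS} whenever $\alpha^*>1$.

For rotationally invariant operators, convex or not, we prove both halves of the
conjecture, for both notions of critical exponent:
$$
p(\Nm)\le p_L(F)\le p_D(F)\le p(\Np).
$$
On the other hand, the conjecture does not extend to $p_L$ for operators with variable
coefficients. There are linear operators with smooth coefficients and ellipticity
constants $\lambda,\Lambda$ which admit positive entire solutions below $p(\Nm)$.

The proof of \eqref{main} is a maximum principle for the quotient
\begin{equation}\label{quot}
\frac{2\sinh\big(v(y)-v(x)\big)}{|y-x|},\qquad v=-\frac{\log u}{\Nm-2}.
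\end{equation}
A bound $1/\rho$ for \eqref{quot} says that, outside \emph{every} sphere of radius
$\rho$, the function $u$ lies above its Kelvin transform with homogeneity $2-\Nm$. This
connects the argument with the method of moving spheres \cite{LZ}, which has been used
for conformally invariant fully nonlinear equations in \cite{LL}. In our case a single
Kelvin transform satisfies no useful equation. However, when the center of the sphere is
optimized as well, the gradients at the two points become parallel to $y-x$. The Hessians
can then be compared by a dilation across this direction and a reflected dilation along
it, and this requires nothing but \eqref{class}. Doubling of variables with a reflection
is the method of Ishii and Lions \cite{IL}. It was used for sharp moduli of continuity in
\cite{AC} and for Liouville theorems with gradient terms in \cite{BQT}. The step added
here is to couple the points through a dilation whose factor is dictated by $u(x)/u(y)$.

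We point out what is not proved. For operators that are not rotationally invariant we
do not obtain the upper bound in \eqref{interval}, nor existence for the Dirichlet
problem. The upper bound is void when $\Lambda/\lambda\ge N-1$, in particular in the
plane, and in that case the conjecture for $p_L$ is settled in all of $\cF$. We also do not
determine the exponent of an individual non-extremal operator.

Section 2 treats a general operator in $\cF$. Section 3 deals with the Dirichlet problem
for rotationally invariant operators, and Section 4 contains the example with variable
coefficients.

\section{The general operator $F(D^2u)$.}

In this section we study \eqref{eq} in the whole space. We use the standard theory of
continuous viscosity solutions \cite{CC,CIL}: the comparison and strong maximum
principles, Hopf's lemma, Harnack's inequality, interior $C^{1,\alpha}$ and boundary
H\"older estimates, and stability. The constants in these estimates are uniform in
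$F\in\cF$. Harnack's inequality also holds for $F(D^2u)+c(x)u=0$ with $c$ bounded, see
\cite{QS08}. Finally, if $F(D^2u_1)\le f_1$ and $F(D^2u_2)\ge f_2$ with $f_i$ continuous,
then
\begin{equation}\label{diff}
\mmm\big(D^2(u_1-u_2)\big)\le f_1-f_2,
\end{equation}
see \cite[Theorem 5.3]{CC} and \cite{A}.

The dimension-like number enters only through the following condition on a real number
$n>2$:
\begin{equation}\label{dim}
F(M+n\,\nn-I)\ge F(M)\qquad\mbox{for all $M$ and all unit vectors $\nu$.}
\end{equation}
Since $\mmm(n\,\nn-I)=\lambda(n-1)-\Lambda(N-1)$, every $F\in\cF$ satisfies \eqref{dim}
with $n=\Nm$. For $F(M)=\tr(AM)$ the condition reads $nA\ge(\tr A)I$, which is the
measure of ellipticity used by Pucci in \cite{P}. The main theorem of the section is the
following.

\begin{theorem}\label{T1}
Let $F\in\cF$ satisfy \eqref{dim} with $n>2$, and set $\kappa=-F(-I)$.

{\rm(a)} If $1<p<p(n)$, then \eqref{eq} has no positive solution in $\R^N$.

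{\rm(b)} If $p=p(n)$, then \eqref{eq} has a positive solution in $\R^N$ if and only if
\begin{equation}\label{extremal}
F(s\,\nn-I)=-\kappa\Big(1-\frac sn\Big)\qquad\mbox{for all $|\nu|=1$ and $0\le s\le n$.}
\end{equation}
In that case the positive solutions are exactly the functions
\begin{equation}\label{bubble}
u(x)=\left(\frac{\sqrt{\kappa(n-2)}\ \rho}{\rho^2+|x-c|^2}\right)^{(n-2)/2},
\qquad\rho>0,\ c\in\R^N.
\end{equation}
\end{theorem}

We prepare the proof with a change of unknown. The operator $G(M)=-F(-M)$ satisfies
\eqref{class} and \eqref{dim} whenever $F$ does. Given $m>0$, put
$$
u=e^{-mv},\qquad k=m(p-1),\qquad \cG[v]=G(D^2v-m\nabla v\otimes\nabla v).
$$
Then $F(D^2u)=-mu\,\cG[v]$, so that for $\theta\ge0$ the equation
$F(D^2u)+m\theta u^p=0$ becomes
\begin{equation}\label{veq}
\cG[v]=\theta e^{-kv}\quad\mbox{in }\R^N.
\end{equation}
Except in Theorem \ref{T3} we take $m=n-2$. Then $p\le p(n)$ means $k\le4$.

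By \eqref{dim} with $M=0$, the function $|y|^{-m}$ satisfies $F(D^2|y|^{-m})\ge0$ for
$y\ne0$. Comparing it with $u$ in exterior domains, we see that every solution of
\eqref{veq} satisfies
\begin{equation}\label{log}
v(y)\le\max_{\partial B_L}v+\log(|y|/L)\qquad\mbox{for }|y|\ge L>0.
\end{equation}

Write $v^x=v(x+\cdot)-v(x)$. We call a nonempty set $\cV$ an \emph{admissible family} if
it is compact in $C^1_{\rm loc}(\R^N)$ and each $v\in\cV$ vanishes at the origin and
solves \eqref{veq} for some $\theta=\theta(v)\ge0$. For such a family we define
$$
\sigma(v)=\sup_{y\ne0}\frac{2\sinh v(y)}{|y|},\qquad\sigma_*=\sup_{v\in\cV}\sigma(v).
$$
The uniform gradient bound in $B_1$ and \eqref{log} give $\sigma_*<\infty$.

Our first lemma produces admissible families. Its first part is the doubling argument of
Pol\'a\v cik, Quittner and Souplet \cite{PQS}.

\begin{lemma}\label{compact}
{\rm(i)} Let $F_j\in\cF$ and $p_j\to p>1$. Let $u_j$ be a positive solution of
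$F_j(D^2u_j)+u_j^{p_j}=0$ in $B_{R_j}(a_j)$, and assume that
$R_ju_j(a_j)^{(p_j-1)/2}\to\infty$. Then there are points $x_j$ and numbers $\mu_j>0$
such that, along a subsequence, $F_j\to F\in\cF$ and $u_j(x_j+\mu_j\,\cdot)/u_j(x_j)$
converges in $C^1_{\rm loc}$ to a bounded positive solution of \eqref{eq} in $\R^N$.

{\rm(ii)} If $u=e^{-mv}$ is a bounded positive solution of \eqref{eq} in $\R^N$, then the
closure $\cV$ of $\{v^x:x\in\R^N\}$ in $C^1_{\rm loc}$ is an admissible family. It is
invariant under all the maps $w\mapsto w^x$, and $\sigma_*>0$.
\end{lemma}

\pf (i) Halving $R_j$, we may assume that $u_j$ is continuous in the closed ball. Let
$x_j$ maximize $(R_j-|x-a_j|)u_j(x)^{(p_j-1)/2}$. Put $d_j=R_j-|x_j-a_j|$ and
$\mu_j=u_j(x_j)^{-(p_j-1)/2}$, so that $d_j/\mu_j\to\infty$. In $B_{d_j/(2\mu_j)}$ the
rescaled function solves the same equation and is bounded by $2^{2/(p_j-1)}$, and it
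equals $1$ at the origin. We conclude by the compactness of $\cF$, the interior
estimates, stability and the strong maximum principle.

(ii) Since $u^{p-1}$ is bounded, Harnack's inequality bounds $u(x+\cdot)/u(x)$ above and
below on each ball, uniformly in $x$. The interior estimates give compactness. The
function $v^x$ solves \eqref{veq} with $\theta=u(x)^{p-1}/m$, which is bounded, so the
limits solve \eqref{veq} as well. Finally $\sigma_*>0$ because $u$ is not constant.
$\Box$

\medskip

The next lemma is the two-point inequality on which the whole section rests. Let $\omega$
be of class $C^2$ near $d>0$, let $\nu$ be a unit vector, and put
$\varphi(z)=\omega(|z|)$. At $z=d\nu$ we have
$$
q:=\nabla\varphi=\omega'\nu,\qquad
H:=D^2\varphi=\omega''\,\nn+\frac{\omega'}d(I-\nn).
$$
For $t>1$ we define
\begin{equation}\label{E}
E=-(t+1)^2\omega''+m(t^2-1)\omega'^2-(n-1)(t-1)^2\frac{\omega'}d .
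\end{equation}

\begin{lemma}\label{two}
Assume \eqref{dim}, and assume that $\omega'>0$, $\omega''\le0$ and $E\ge0$ at $d$.

{\rm(i)} Let $X,Y$ be symmetric matrices such that the form
\begin{equation}\label{Q}
\cQ(\xi,\eta)=H(\eta-\xi)\cdot(\eta-\xi)+X\xi\cdot\xi-Y\eta\cdot\eta
\end{equation}
is nonnegative, and let $\nu,\nu_2,\dots,\nu_N$ be an orthonormal basis. Then
$$
G(X-mq\otimes q)-t^2G(Y-mq\otimes q)\ge
\lambda\Big(E+\cQ(\nu,-t\nu)+\sum_{i=2}^N\cQ(\nu_i,t\nu_i)\Big).
$$

{\rm(ii)} Let $\cG[v_1]\le g_1$ near $x_0$ and $\cG[v_2]\ge g_2$ near $y_0=x_0+d\nu$,
with $v_i,g_i$ continuous. If $v_2(y)-v_1(x)-\varphi(y-x)$ has a local maximum at
$(x_0,y_0)$, then
$$
g_1(x_0)-t^2g_2(y_0)\ge\lambda E.
$$
\end{lemma}

\pf We first show that, for $P\ge0$ and $\beta>0$ with $\tr P\ge n\beta$,
\begin{equation}\label{trace}
G(M+P-\beta I)\ge G(M)+\lambda(\tr P-n\beta).
\end{equation}
Let $P_0=n\beta P/\tr P$. Diagonalizing $P_0$, we write $P_0-\beta I$ as a combination,
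with nonnegative coefficients, of matrices $n\,\xi\otimes\xi-I$ with $|\xi|=1$. By
\eqref{dim} and homogeneity, adding it does not decrease $G$. The remaining matrix
$P-P_0$ is nonnegative and has trace $\tr P-n\beta$. This gives \eqref{trace}.

Now let $B=X-t^2Y+(t-1)^2H$. Since $B\xi\cdot\xi=\cQ(\xi,t\xi)$, we have $B\ge0$.
Moreover
$$
B\nu\cdot\nu+4t\omega''=\cQ(\nu,-t\nu).
$$
A direct computation gives
$$
(X-mq\otimes q)-t^2(Y-mq\otimes q)=P-\beta I,\qquad P=B+\gamma\,\nn,
$$
where
$$
\beta=(t-1)^2\frac{\omega'}d>0,\qquad
\gamma=\beta-(t-1)^2\omega''+m(t^2-1)\omega'^2>0 .
$$
Thus $P\ge0$, and
$$
\tr P-n\beta=E+\tr B+4t\omega''=E+\cQ(\nu,-t\nu)+\sum_{i=2}^N\cQ(\nu_i,t\nu_i)\ge0.
$$
Part (i) follows from \eqref{trace} with $M=t^2(Y-mq\otimes q)$.

For (ii) we use the theorem on sums \cite[Theorem 3.2]{CIL}. For each $\ep>0$ it gives
$(q,X)\in\bar J^{2,-}v_1(x_0)$ and $(q,Y)\in\bar J^{2,+}v_2(y_0)$ with
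$\cQ(\xi,\eta)\ge-\ep(|\xi|^2+|\eta|^2)$. We have $G(X-mq\otimes q)\le g_1(x_0)$ and
$G(Y-mq\otimes q)\ge g_2(y_0)$. Apply (i) to $X+\ep I$ and $Y-\ep I$, and let
$\ep\to0$. $\Box$

\medskip

We now maximize the quotient \eqref{quot}. Put $V(x)=\frac12\log(1+|x|^2)$.

\begin{proposition}\label{key}
Assume \eqref{dim} and $0<k\le4$. Let $\cV$ be an admissible family with $\sigma_*>0$.
Suppose that, for some $\delta>0$,
\begin{equation}\label{open}
v\in\cV,\ \ \sigma(v)>\sigma_*-\delta\quad\Longrightarrow\quad
v^x\in\cV\ \mbox{ for all $x$ close enough to $0$.}
\end{equation}
Then $k=4$, and $\cV$ contains a function of the form
$V(\sigma_*(\cdot-c))+{\rm const}$.
\end{proposition}

\pf Replacing each $v$ by $v(\cdot/\sigma_*)$, we assume that $\sigma_*=1$.

\smallskip\noindent{\it Step 1. A test at contact points.}
Let $h$ be an increasing diffeomorphism of $(0,\infty)$, let $\sigma>0$, and put
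$\omega(d)=h^{-1}(\sigma d)$. Suppose that $v\in\cV$ and that
$v(y)-v(x)-\omega(|y-x|)$ has a local maximum, equal to zero, at a pair $x_0\ne y_0$. Set
$$
s=v(y_0)-v(x_0),\qquad t=e^{2s},\qquad T=\tanh s=\frac{t-1}{t+1}.
$$
We have $\omega''=-\omega'^2h''/h'$ and $\omega'/d=\omega'^2h'/h$, with $h$ evaluated at
$s$. Hence
$$
E=(t+1)^2\omega'^2J_h(s),\qquad J_h=\frac{h''}{h'}+mT-(m+1)T^2\frac{h'}h .
$$
If $h''(s)\ge0$ and $J_h(s)\ge0$, then Lemma \ref{two}(ii) gives
\begin{equation}\label{test}
0\le\lambda E\le\theta e^{-kv(x_0)}\big(1-e^{(4-k)s}\big)\le0 .
\end{equation}

\smallskip\noindent{\it Step 2. The supremum is attained.}
For $0\le\ep\le1/2$ let
$$
h_\ep(s)=2\sinh s\,\Big(\frac{\sinh s}{\cosh^2s}\Big)^\ep,\qquad
D=1+\ep-2\ep T^2\in[1/2,3/2].
$$
Then $h_\ep'/h_\ep=D/T$, so $h_\ep$ is an increasing diffeomorphism of $(0,\infty)$, and
\begin{align*}
\frac{h_\ep''}{h_\ep'}&=T+\frac\ep T\Big[1-2T^2-\frac{4T^2(1-T^2)}D\Big],\\
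J_{h_\ep}&=\frac\ep T\Big[(1-2T^2)\big(1-(m+1)T^2\big)-\frac{4T^2(1-T^2)}D\Big].
\end{align*}
Uniformly in $\ep$, the two brackets tend to $1$ as $T\to0$, and to $-1$ and $m$,
respectively, as $T\to1$. So there is a compact interval $K\subset(0,\infty)$ such that
$h_\ep''>0$ and $J_{h_\ep}>0$ outside $K$, for all $0<\ep\le1/2$.

Let $\sigma_\ep$ be the supremum of $h_\ep(v(y))/|y|$ over all $v\in\cV$ and all $y$ with
$v(y)>0$. Then $0<\sigma_\ep\le1$, and $\sigma_\ep\to1$ as $\ep\to0$. For $\ep>0$ the
factor $h_\ep(s)/\sinh s$ tends to zero at both ends of $(0,\infty)$. Along a maximizing
sequence, $v(y)$ therefore stays in a compact subset of $(0,\infty)$, and so does $|y|$.
Hence $\sigma_\ep$ is attained at some $(v_\ep,y_\ep)$.

For small $\ep$ we have $\sigma(v_\ep)\ge\sigma_\ep>1-\delta$. By \eqref{open},
$$
v_\ep(y)-v_\ep(x)\le h_\ep^{-1}(\sigma_\ep|y-x|)
$$
for all $x$ near $0$ and all $y\ne x$, with equality at $(0,y_\ep)$. Since \eqref{test}
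excludes $E>0$, we must have $v_\ep(y_\ep)\in K$. Letting $\ep\to0$, we find $v\in\cV$
and $\bar y\ne0$ with $2\sinh v(\bar y)=|\bar y|$.

From now on $v$ is this function, $u=e^{-mv}$, and
$$
\omega(d)=\operatorname{arcsinh}(d/2),\qquad\varphi(z)=\omega(|z|).
$$
This corresponds to $h=h_0$, for which $h''>0$ and $J_h\equiv0$. We have $\theta>0$.
Otherwise $u$ would be a positive entire solution of $F(D^2u)=0$, hence a constant by
Harnack's inequality. By \eqref{open}, Step 1 applies at $(0,\bar y)$, and \eqref{test}
gives $k=4$.

\smallskip\noindent{\it Step 3. The contact set has open projections.}
Let
$$
\Gamma=\{(x,y):\ x\ne y,\ \ v^x\in\cV,\ \ v(y)-v(x)=\varphi(y-x)\},
$$
and let $\Gamma_1,\Gamma_2$ be its projections on the first and second factors. The set
$\Gamma$ is nonempty, and it is relatively closed in $\{x\ne y\}$. If
$(x_0,y_0)\in\Gamma$, then $\sigma(v^{x_0})=1$. By \eqref{open} there is a closed ball
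$\bar B$, centered at $x_0$ and not containing $y_0$, such that
\begin{equation}\label{ineq}
v^x\in\cV\quad\mbox{and}\quad v(y)-v(x)\le\varphi(y-x)\qquad
\mbox{for all }x\in\bar B,\ y\in\R^N.
\end{equation}
In particular $\nabla v(x)=\nabla v(y)=\nabla\varphi(y-x)$ on $\Gamma$. Since
$\omega'(d)=(4+d^2)^{-1/2}$, the map $\nabla\varphi$ is a diffeomorphism of
$\R^N\setminus\{0\}$ onto $B_{1/2}\setminus\{0\}$. Calling its inverse $\zeta$, we get
\begin{equation}\label{maps}
y=x+\zeta(\nabla v(x)),\qquad x=y-\zeta(\nabla v(y))\qquad\mbox{on }\Gamma .
\end{equation}
So $\Gamma$ is the graph of a homeomorphism from $\Gamma_1$ onto $\Gamma_2$.

With $(x_0,y_0)$ and $\bar B$ as above, define
$$
\tilde v(y)=\min_{x\in\bar B}\big(v(x)+\varphi(y-x)\big).
$$
Then $\tilde v\ge v$, with equality at $y_0$. By \eqref{maps} the only minimizer for
$y=y_0$ is $x_0$. Hence, for $y$ near $y_0$, all minimizers are interior to $\bar B$.
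Suppose that a smooth function $\phi$ touches $\tilde v$ from below at such a point
$y_1$, and let $x_1$ be a minimizer. Then $\phi(y)-v(x)-\varphi(y-x)$ has a local
maximum at $(x_1,y_1)$. We apply Lemma \ref{two}(ii) with $t=e^{2\varphi(y_1-x_1)}$, for
which $E=0$, and obtain
$$
\cG[\phi](y_1)\le t^{-2}\theta e^{-4v(x_1)}=\theta e^{-4\tilde v(y_1)}.
$$
This means that $\tilde u=e^{-m\tilde v}$ satisfies
$F(D^2\tilde u)+m\theta\tilde u^p\ge0$ near $y_0$. As $\tilde u\le u$, \eqref{diff} gives
$\mmm(D^2(u-\tilde u))\le0$. By the strong maximum principle, $u=\tilde u$ near $y_0$.
Therefore $\Gamma_2$ is open. By invariance of domain, $\Gamma_1$ is open too.

\smallskip\noindent{\it Step 4. Regularity on the contact set.}
Let $\bar B'$ be a small closed ball centered at $y_0$. By Step 3, near $y_0$ and near
$x_0$ we have, respectively,
$$
u(y)=\max_{x\in\bar B}u(x)e^{-m\varphi(y-x)},\qquad
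u(x)=\min_{y\in\bar B'}u(y)e^{m\varphi(y-x)}.
$$
Thus $u$ is locally semiconvex in $\Gamma_2$ and locally semiconcave in $\Gamma_1$.
Either property implies that $u$ is locally $C^{1,1}$. Indeed, with the appropriate sign
and a constant $C$ that is locally independent of $a$, the function
$$
g(x)=\pm\big(u(x)-u(a)-\nabla u(a)\cdot(x-a)\big)+C|x-a|^2
$$
is nonnegative and vanishes at $a$. It satisfies $\mmm(D^2g)\le C'$ and
$\mmp(D^2g)\ge-C'$, so Harnack's inequality gives $g\le C''|x-a|^2$.

The maps in \eqref{maps} are consequently locally Lipschitz. For almost every
$x\in\Gamma_1$, the function $v$ is then twice differentiable both at $x$ and at the
corresponding point $y$.

\smallskip\noindent{\it Step 5. Identification of $v$.}
At such a pair write $z=y-x=d\nu$, $t=e^{2\omega(d)}$, $X=D^2v(x)$ and $Y=D^2v(y)$. By
\eqref{ineq} the form $\cQ$ is nonnegative. Equation \eqref{veq} holds pointwise at $x$
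and $y$, with $k=4$, so the left-hand side in Lemma \ref{two}(i) is zero. Hence $\cQ$
vanishes at $(\nu,-t\nu)$ and at each $(\nu_i,t\nu_i)$. These are minimum points of
$\cQ$, so $X\xi=H(\eta-\xi)$ at each of them. Since $z(x)=\zeta(\nabla v(x))$ has
derivative $H^{-1}X$, we find
$$
Dz=-(t+1)\,\nn+(t-1)(I-\nn).
$$
On the other hand $d=(t-1)/\sqrt t$ and $\omega'=\sqrt t/(t+1)$. The map
$z\mapsto e^{-\omega(|z|)}z/|z|$ therefore has derivative
$$
-\frac1{t+1}\,\nn+\frac1{t-1}(I-\nn),
$$
which is the inverse of $Dz$. So the locally Lipschitz function
$c(x)=x-e^{-\omega(d)}\nu$ has zero derivative almost everywhere in $\Gamma_1$.

Let $O$ be a component of $\Gamma_1$, and let $c$ be the value of this function on $O$.
For $x\in O$ and $r=e^{-\omega(d)}\in(0,1)$ we have
$$
x=c+r\nu,\qquad y=c+\frac\nu r,\qquad
\nabla v(x)=\nabla v(y)=\frac r{1+r^2}\,\nu .
$$
The set $O$ is open. It is also relatively closed in $B_1(c)\setminus\{c\}$, because
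$\Gamma$ is closed off the diagonal. As $N\ge2$, it is the whole punctured ball. The last
formula now says that $\nabla v=\nabla V(\cdot-c)$ off the point $c$ and the sphere
$\partial B_1(c)$. By continuity this holds everywhere. $\Box$

\medskip

We can now prove the main theorem of the section.

\noindent{\bf Proof of Theorem \ref{T1}.}
Let $u=e^{-mv}$ be a positive solution in $\R^N$, with $p\le p(n)$. Let ${\cal W}$ be the
closure in $C^1_{\rm loc}$ of the set of functions $v(a+\mu\,\cdot)-v(a)$, with
$a\in\R^N$ and $\mu>0$. This set is invariant under the same translations and dilations.
By Lemma \ref{compact}(i), applied to $u$ in the balls $B_j$, it contains a function
$\bar v$ such that $e^{-m\bar v}$ is a bounded solution of \eqref{eq}. The family that
Lemma \ref{compact}(ii) associates with $\bar v$ is contained in ${\cal W}$ and satisfies
\eqref{open}. Proposition \ref{key} gives $k=4$, which proves (a). It also gives
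$V\in{\cal W}$.

There are thus functions $v_j=v(a_j+\mu_j\,\cdot)-v(a_j)$ converging to $V$ in
$C^1_{\rm loc}$. We claim that the admissible family
$$
\cV_j=\{v_j^x:\ |x|\le2\}
$$
satisfies \eqref{open} for $j$ large. For the function $V$, the quotient \eqref{quot}
equals
$$
\frac{|y|^2-|x|^2}{|y-x|\sqrt{(1+|x|^2)(1+|y|^2)}} .
$$
It takes the value $1$ at $x=\nu/2$, $y=2\nu$. For $|x|=2$ it is nonpositive if
$|y|\le2$, and it is at most $(|y|+2)/\sqrt{5(1+|y|^2)}\le4/5$ if $|y|>2$. The quotients
for $v_j$ converge to it uniformly on bounded sets. For $|x|=2$ and $|y|\ge10$,
\eqref{log} with $L=10$ gives
$$
\frac{2\sinh(v_j(y)-v_j(x))}{|y-x|}\le\frac{e^{v_j(y)-v_j(x)}}{|y|-2}
\le(1+o(1))\frac{\sqrt{101}}{8\sqrt5}<\frac45 .
$$
Hence the supremum of $\sigma$ over $\cV_j$ is at least $1-o(1)$, while
$\sigma(v_j^x)\le4/5+o(1)$ for $|x|=2$. This proves the claim, with $\delta=1/10$.

Applying Proposition \ref{key} to $\cV_j$, we conclude that
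$u=a(1+|x-c|^2/\rho^2)^{-m/2}$ for some $a,\rho>0$ and $c\in\R^N$. For such a function,
with $x-c=r\nu$,
$$
D^2u=\frac{mu}{\rho^2+r^2}\,(s\,\nn-I),\qquad s=\frac{nr^2}{\rho^2+r^2}.
$$
Equation \eqref{eq} with $p=p(n)$ therefore reads
$$
F(s\,\nn-I)=-\frac{\rho^2a^{p-1}}m\Big(1-\frac sn\Big),\qquad|\nu|=1,\ 0\le s<n .
$$
This is equivalent to \eqref{extremal} together with $\rho^2a^{p-1}=\kappa m$, and (b)
follows. $\Box$

\medskip

Taking $n=\Nm$ we obtain the result announced in the introduction.

\begin{theorem}\label{T2}
Every $F\in\cF$ satisfies $p_L(F)\ge p(\Nm)$. Equality holds if and only if
\begin{equation}\label{Qminus}
F(s\,\nn-I)=\lambda(s-\Nm)\qquad\mbox{for all $|\nu|=1$ and $0\le s\le\Nm$,}
\end{equation}
and in particular it holds for $F=P^-$. Moreover, for $1<p<p(\Nm)$ there is a constant
$C=C(N,\lambda,\Lambda,p)$ such that, for every $F\in\cF$, every positive solution of
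\eqref{eq} in an open set $\Omega\ne\R^N$ satisfies
$$
u(x)\le C\operatorname{dist}(x,\partial\Omega)^{-2/(p-1)} .
$$
\end{theorem}

\pf The inequality is Theorem \ref{T1}(a) with $n=\Nm$. If \eqref{extremal} holds for
this $n$, then ellipticity in the direction $\nn$ gives $\kappa/n\ge\lambda$. The bound
$F(\nn-I)\ge-\Lambda(N-1)=-\lambda(n-1)$ gives $\kappa/n\le\lambda$. So \eqref{extremal}
is equivalent to \eqref{Qminus}.

If \eqref{Qminus} holds, there is a solution at $p=p(\Nm)$, and equality follows.
Conversely, suppose that $p_L(F)=p(\Nm)$. Then there are positive entire solutions for a
sequence $p_j\to p(\Nm)$. By Lemma \ref{compact}(i) there is one at $p(\Nm)$, and Theorem
\ref{T1}(b) gives \eqref{Qminus}. The operator $P^-$ is the minimum over $|\xi|=1$ of the
linear operators with matrices $\Lambda I-(\Lambda-\lambda)\xi\otimes\xi$. So it belongs
to $\cF$, and it satisfies \eqref{Qminus} by direct substitution.

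Finally, a sequence violating the estimate would produce, by Lemma \ref{compact}(i), a
positive entire solution for some operator in $\cF$. This contradicts Theorem
\ref{T1}(a). $\Box$

\medskip

\bremark
The proof does not use the theorems of \cite{GS} and \cite{CGS} on entire solutions. They
are the case $F=\tr$, $n=N$ of Theorem \ref{T1}. Condition \eqref{dim} may of course be
checked after any linear change of variables.
\eremark

For concave operators the argument can be adapted to the fundamental solution. Armstrong,
Sirakov and Smart \cite{ASS} associate with each $F\in\cF$ a number $\alpha^*>-1$. When
$\alpha^*>0$, there is a positive solution $\Phi$ of $F(D^2\Phi)=0$ in
$\R^N\setminus\{0\}$ which is homogeneous of degree $-\alpha^*$.

\begin{theorem}\label{T3}
Let $F\in\cF$ be concave, with $\alpha^*>0$. Then $p_L(F)\ge1+4/(\alpha^*+1)$. If $F$ is
also rotationally invariant, then $p_L(F)\ge1+4/\alpha^*$.
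\end{theorem}

\pf Concavity and homogeneity give $F(M+X)\ge F(M)+F(X)$. In the rotationally invariant
case $\Phi=|x|^{-\alpha^*}$, see \cite{ASS}. Then \eqref{dim} holds with
$n=\alpha^*+2$, and Theorem \ref{T1} applies.

In general take $m=\alpha^*$ and $\varrho=\Phi^{-1/m}$. This function is homogeneous of
degree one, and it is $C^2$ off the origin by the Evans--Krylov theorem \cite{CC}. It
satisfies
\begin{equation}\label{gauge}
G\big(D^2\varrho-(m+1)\varrho^{-1}\nabla\varrho\otimes\nabla\varrho\big)=0,\qquad
\nabla\varrho\ne0.
\end{equation}
Suppose that there is a positive entire solution with $p<1+4/(m+1)$, that is, with
$b:=k/4<m/(m+1)$. Lemma \ref{compact} gives an admissible family $\cV$ that is invariant
under translations. Comparison with $\Phi$ yields \eqref{log} up to an additive constant,
so again $0<\sigma_*<\infty$.

Choose $\gamma\in(0,1)$ with $b(1+m/\gamma)<m$, and let $h(s)=(\sinh bs)^{1/\gamma}$.
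Since $b<\gamma<1$, the ratio $h(s)/\sinh s$ tends to zero at both ends of $(0,\infty)$.
As in Step 2 above, the supremum $\sigma$ of $h(v(y))/\varrho(y)$ is attained at some
$(v,\bar y)$. Put $\omega=h^{-1}(\sigma\,\cdot)$ and $\varphi=\omega(\varrho)$. Then
$v(y)-v(x)-\varphi(y-x)$ has a maximum at $(0,\bar y)$.

Let $s=v(\bar y)$, $t=e^{2bs}$ and $T=\tanh bs$, and let $q,H$ be the gradient and the
Hessian of $\varphi$ at $\bar y$. We use the theorem on sums as in Lemma \ref{two}, but
only with the vectors $(\xi,t\xi)$. Since $G$ is subadditive, this gives
$$
0=t^2\theta e^{-ks}-\theta\le G(Z),\qquad Z=(t-1)^2H-m(t^2-1)\,q\otimes q .
$$
On the other hand,
$$
\frac Z{(t-1)^2}=\omega'\Big(D^2\varrho-\frac{m+1}\varrho\nabla\varrho\otimes\nabla\varrho\Big)
-\omega'^2\Big[\frac{h''}{h'}-(m+1)\frac{h'}h+\frac mT\Big]\nabla\varrho\otimes\nabla\varrho .
$$
The bracket equals $T^{-1}\big(m-mb/\gamma-b(1-T^2)\big)$, which is positive. By
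\eqref{gauge} we get $G(Z)<0$, a contradiction. $\Box$

\section{The rotationally invariant operators.}

In this section $F\in\cF$ depends only on the eigenvalues of its argument, and we consider
the problem
\begin{equation}\label{dir}
F(D^2u)+u^p=0,\quad u>0\quad\mbox{in }\Omega,\qquad u=0\quad\mbox{on }\partial\Omega,
\end{equation}
where $\Omega$ is a bounded $C^2$ domain. We prove the conjecture of \cite{EFQ} in this
class.

\begin{theorem}\label{T4}
Let $F\in\cF$ be rotationally invariant. If $1<p<p_L(F)$, and in particular if
$1<p<p(\Nm)$, then \eqref{dir} has a solution, and its solutions are uniformly bounded.
If $\Np>2$ and $p\ge p(\Np)$, then \eqref{dir} has no solution in a ball. Consequently
$$
p(\Nm)\le p_L(F)\le p_D(F)\le p(\Np).
$$
For $F=P^-$ we have $p_L=p_D=p(\Nm)$.
\end{theorem}

The proof needs two preliminary results. The first is a moving plane argument of the type
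used by Dancer \cite{D} for the Laplacian and by Quaas and Sirakov \cite{QS06} for
Pucci's operators.

\begin{lemma}\label{half}
Let $\cU$ be the set of solutions of \eqref{eq} in $\{x_N>0\}$ that satisfy $0\le u\le1$
and vanish continuously on $\{x_N=0\}$. If $1<p<p_L(F)$, then $\cU=\{0\}$.
\end{lemma}

\pf The set $\cU$ is invariant under horizontal translations. It is compact for locally
uniform convergence up to the boundary and $C^1_{\rm loc}$ convergence inside. Put
$u_\mu(x)=u(x',2\mu-x_N)$ and $\Sigma_\mu=\{0<x_N<\mu\}$. By \eqref{diff}, the function
$z=u_\mu-u$ satisfies $\mmm(D^2z)\le u^p-u_\mu^p$ in $\Sigma_\mu$. Call $\mu>0$ bad if
$z$ is negative somewhere in $\Sigma_\mu$ for some $u\in\cU$.

If $\mu$ is bad, then $z(x)/\cos(x_N/\mu)$ attains a negative minimum over
$\cU\times\overline\Sigma_\mu$, at some $u$ and some point $x=(0,x_N)\in\Sigma_\mu$.
Testing with the corresponding multiple of $\cos(x_N/\mu)$, we obtain
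\begin{equation}\label{bad}
\frac\lambda{\mu^2}\le p\,u(x)^{p-1}\le p,\qquad
|\partial_Nz(x)|\le\frac{\tan1}\mu\,|z(x)| .
\end{equation}
Suppose that bad values exist, and let $\mu_0$ be their infimum. By \eqref{bad},
$\mu_0>0$, and by continuity $\mu_0$ is not bad. We pass to the limit along bad values
tending to $\mu_0$. This gives $u\in\cU$ and a point $x$ with $u(x)>0$ and
$0<x_N\le\mu_0$, such that $z=u_{\mu_0}-u$ satisfies $z(x)=\partial_Nz(x)=0$. But $z\ge0$
and $\mmm(D^2z)\le0$ in $\Sigma_{\mu_0}$, and $z>0$ on $\{x_N=0\}$. This contradicts the
strong maximum principle or Hopf's lemma.

So every $u\in\cU$ is nondecreasing in $x_N$. Its translates $u(x',x_N+j)$ increase to a
nonnegative entire solution, which must be zero. Hence $u=0$. $\Box$

\medskip

The second result takes the place of Pohozaev's identity in the ball. For convex or
concave operators, radial results of this kind are in \cite{FQ03,FQ06}. With
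$G(M)=-F(-M)$ as before, we write $\Psi(a,b)=G(aI-b\,\nn)$.

\begin{proposition}\label{ball}
Assume that, for some $n>2$,
\begin{equation}\label{dual}
\Psi(a+s,\,b+ns)\ge\Psi(a,b)\qquad\mbox{for all }a,b,s\ge0.
\end{equation}
If $p\ge p(n)$, then \eqref{dir} has no solution in a ball.
\end{proposition}

\pf Let $u$ be a solution in $B_R$. By the theorem of Da Lio and Sirakov \cite{DS} on
viscosity solutions, $u$ is radial and decreasing. For $r>0$ the equation can be solved
for $u''$ as a continuous function of $u$ and $\tau=u'/r$. Since $u\in C^1$, it follows
that $u\in C^2(0,R)$.

Let $\tau_0(r)=-u(r)^p/\kappa$, where $\kappa=-F(-I)$, so that $F(D^2u)=F(\tau_0I)$. By
ellipticity,
$$
r\tau'=u''-\tau=-\ell(r)\,(\tau-\tau_0(r)),\qquad\Np\le\ell(r)\le\Nm .
$$
Suppose that $|\tau(r_0)-\tau_0(0)|>\sup_{[0,r_0]}|\tau_0-\tau_0(0)|$ for some $r_0$.
Integrating backwards gives $|\tau|\ge cr^{-\Np}$ near $0$, which is impossible because
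$u'$ is bounded. Hence $\tau(r)\to\tau_0(0)$ as $r\to0$.

Now put $m=n-2$, $w=u^{-2/m}$ and $\beta=w'/r\ge0$. The function $\beta$ is continuous on
$[0,R)$ and $C^1$ on $(0,R)$, and the equation becomes
$$
\Psi\Big(w\beta,\ \frac n2r^2\beta^2-wr\beta'\Big)=\frac2m\,w^{-\gamma},\qquad
\gamma=\frac{m(p-1)}2-2\ge0 .
$$
Let $\psi=\Psi(w\beta,\frac n2r^2\beta^2)$. Then $\psi=\frac2mw^{-\gamma}$ wherever
$\beta'=0$, and also at $r=0$, by the value of $\tau(0)$.

Suppose that $(r_1,r_2)$ is a component of $\{\beta'>0\}$. Since $w$ is nondecreasing, on
this interval
\begin{equation}\label{psi}
\psi(r)+\lambda wr\beta'\le\frac2m\,w(r)^{-\gamma}\le\frac2m\,w(r_1)^{-\gamma}=\psi(r_1).
\end{equation}
The derivative of the pair $(w\beta,\frac n2r^2\beta^2)$ is
$r\beta^2(1,n)+\beta'(w,nr^2\beta)$. By \eqref{dual} and ellipticity,
$$
\psi'\ge\beta'\,(N\lambda w-\Lambda nr^2\beta)\qquad\mbox{a.e. in }(r_1,r_2).
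$$
If $r_1=0$, then $\psi$ increases near $0$, which contradicts \eqref{psi}. If $r_1>0$, we
get $\lambda wr\beta'\le C(\beta(r)-\beta(r_1))$ near $r_1$. Gronwall's lemma then makes
$\beta$ constant there, again a contradiction.

Thus $\beta$ is nonincreasing, and $w\le w(0)+\beta(0)r^2/2$. This is incompatible with
$u(R)=0$. $\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{T4}.}
Let $1<p<p_L(F)$. We follow the usual scheme of blow-up and degree theory
\cite{GS2,FLN,QS06}. For $\tau\ge0$ consider the nonnegative solutions of
\begin{equation}\label{hom}
F(D^2u)+u^p+\tau=0\quad\mbox{in }\Omega,\qquad u=0\quad\mbox{on }\partial\Omega .
\end{equation}

There are none for large $\tau$. Indeed, fix a ball $B_r(a)\subset\subset\Omega$. The
function $\phi=(r^2-|x-a|^2)^2$ satisfies $\mmm(D^2\phi)\ge-C\phi$ in this ball. If
$\tau>0$, then $u>0$ and $u^p+\tau\ge\tau^{1-1/p}u$. Touching $u$ from below in the ball
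by a multiple of $\phi$ gives $\tau^{1-1/p}\le C$.

The solutions of \eqref{hom} are uniformly bounded. Otherwise we rescale an unbounded
sequence at its maximum points. The interior and boundary estimates give a limit with
maximum $1$. It is either a positive entire solution of \eqref{eq} or, after a rigid
motion, an element of $\cU$. The choice of $p$ and Lemma \ref{half} exclude both.

For $g\in C(\overline\Omega)$, let ${\cal L}g$ be the solution of $F(D^2u)=-g$ with zero
boundary values. The maps $u\mapsto{\cal L}(u^p+\tau)$ form a compact homotopy in the
cone of nonnegative continuous functions. By the two facts above, the fixed point index
of $u\mapsto{\cal L}(u^p)$ in a large ball is $0$. In a small ball it is $1$, because
$\|{\cal L}(u^p)\|_\infty\le C\|u\|_\infty^p$. So there is a nonzero fixed point, and it
solves \eqref{dir}.

Next, $\mmm(I-\Np\,\nn)=0$, so \eqref{dual} always holds with $n=\Np$. Proposition
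\ref{ball} gives the nonexistence statement, and Theorem \ref{T2} completes the chain of
inequalities. For $F=P^-$ we have $\Psi(a,b)=\lambda(\Nm a-b)$ when $b\ge0$. Then
\eqref{dual} holds with $n=\Nm$, and $p_D(P^-)\le p(\Nm)$. $\Box$

\medskip

\bremark
The exponent $p(\Np)$ in the nonexistence statement cannot be lowered. For $1<p<p(\Np)$,
the equation $Q^+u+u^p=0$ has a positive radial solution in the ball
\cite[Theorem 2.1]{EFQ}. Since $u^p$ is decreasing, $u'/r$ is increasing, so that
$u''\ge u'/r$. Therefore $u$ also solves \eqref{dir} for the operator
$F(M)=\lambda\tr M+(\Lambda-\lambda)\mu_{\max}(M)$.
\eremark

\section{The operators with variable coefficients.}

Linear operators with bounded coefficients are also considered in the discussion of
critical exponents in \cite{EFQ}. In this section we show that Theorem \ref{T2} does not
extend to them. A related phenomenon, for the inequalities $au^p\le-\Delta u\le u^p$, was
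studied by Taliaferro \cite{T}.

\begin{theorem}\label{T5}
For every $p<p(\Nm)$ close enough to $p(\Nm)$, there is a smooth matrix field $A$ on
$\R^N$, with $\lambda I\le A(x)\le\Lambda I$, such that
$$
\tr\big(A(x)D^2u\big)+u^p=0
$$
has a smooth positive solution in $\R^N$.
\end{theorem}

\pf Let $n=\Nm$ and $m=n-2$. On radial functions $Q^-u=\lambda(u''+(n-1)u'/r)$. Let $U$
be the function \eqref{bubble} with $\kappa=\lambda n$, $\rho=1$ and $c=0$. It satisfies
$Q^-U+U^{p(n)}=0$ and $U(r)=r^{-m}U(1/r)$. Fix $\delta>0$ so that $D^2U<0$ in
$\overline B_{3\delta}$. In this ball
\begin{equation}\label{strict}
\Lambda\Delta U<-U^{p(n)}<\lambda\Delta U<0 .
\end{equation}

Put $\tau=m(p(n)-p)$, and let $y$ solve
$$
y(s)=U(0)-\frac1{\lambda m}\int_0^s\big(1-(\sigma/s)^m\big)\,\sigma^{1-\tau}y(\sigma)^p\,d\sigma .
$$
For $\tau=0$ the solution is $U$. By continuous dependence, for small $\tau>0$ the
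solution exists and is positive on $[0,1/\delta]$, and it tends to $U$ as $\tau\to0$. It
satisfies $\lambda(y''+(n-1)y'/s)+s^{-\tau}y^p=0$. Hence $u_p(r)=r^{-m}y(1/r)$ is a
positive solution of $Q^-u+u^p=0$ in $\{|x|\ge\delta\}$, and $u_p\to U$ in
$C^2([\delta,3\delta])$ as $p\to p(n)$.

Let $u=\chi U+(1-\chi)u_p$, where $\chi$ is a smooth cut-off function, equal to $1$ near
$\overline B_\delta$ and supported in $B_{2\delta}$. By \eqref{strict}, for $p$ close to
$p(n)$ the smooth function $a=-u^p/\Delta u$ takes values in $(\lambda,\Lambda)$ on
$\overline B_{3\delta}$. Thus $u$ solves the equation with matrix $aI$ in $B_{3\delta}$,
and with the matrix of $Q^-$ outside $B_{2\delta}$. A smooth convex interpolation of the
two matrices in $B_{3\delta}\setminus B_{2\delta}$ gives $A$. $\Box$

\end{document}
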